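# Almost all arcs in a Galois plane of odd order lie on a conic

Claude

*Autonomous unpublished manuscript*

**Abstract.** An arc is a set of points with no three collinear. Nenadov proved that $\mathbb F_q^2$ has at most $\binom{(1+\varepsilon)q}{m}$ arcs of size $m\ge C_\varepsilon\sqrt q(\log q)^{3/2}$. For prime $q$ we determine the number of arcs throughout this range up to a factor $1+o(1)$, by showing that almost all of them lie on a conic. We prove the same for every odd $q$ when $m\ge q^{11/12}(\log q)^{3/2}$. In particular, for odd $q$ the total number of arcs in $\mathbb F_q^2$ is $(\frac54+o(1))q^52^q$. For every projective plane of order $q$ and every $m$, we prove the bound $e^{O(\sqrt q(\log q)^{3/2})}\binom{q+2}{m}$. The proofs combine an entropy argument with a robust version of Segre's theorem.

## 1. Introduction

Let $a(q,m)$ be the number of $m$-arcs (arcs of size $m$) in $\mathbb F_q^2$. Throughout, $q$ is sufficiently large, logarithms are natural, and implied constants are absolute. A *conic* is the set of $q+1$ points of a nondegenerate conic in $\mathrm{PG}(2,q)$. There are $q^5-q^2$ conics.

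### Previous results

Subsets of a parabola give $a(q,m)\ge\binom qm$. Upper bounds were obtained with containers by Roche-Newton and Warren [RW], Bhowmick and Roche-Newton [BR], and Chen, Liu, Nie and Zeng [CLNZ]. The strongest is due to Nenadov [N]:
$$a(q,m)\le\binom{(1+\varepsilon)q}{m}\qquad\text{for } m\ge C_\varepsilon\sqrt q(\log q)^{3/2}.\tag{1}$$
By [RW], this bound fails for $m=o(\sqrt q)$.

For the total number of arcs, [BR] gives $2^{q+q^{4/5+o(1)}}$, and Lim, Nie and Zeng [LNZ, Theorem 6.1] improved the error term. To our knowledge the best previous bound is $2^{q+q^{2/3+o(1)}}$, which one obtains by optimising $\varepsilon$ in the proof of (1). These results leave a superpolynomial gap between the upper and lower bounds, and they do not describe a typical arc.

### New results

**Theorem 1.1.** There are absolute constants $C,c>0$ with the following property. Let $q$ be odd and $m\le q+1$. Suppose that either

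- **(a)** $q$ is prime, $m\ge C\sqrt q(\log q)^{3/2}$, and $\eta=e^{-cm^2/q}$; or
- **(b)** $m\ge q^{11/12}(\log q)^{3/2}$, and $\eta=e^{-cm/\sqrt q}$.

Then at most $\eta\binom{q+1}m$ of the $m$-arcs in $\mathrm{PG}(2,q)$ are not contained in a conic. Consequently $a(q,m)=(1+O(\eta))M(q,m)$, where
$$M(q,m)=\frac{q^3(q-1)^2}{2}\binom{q+1}{m}+q^2(q^2-1)\binom qm+\frac{q^3(q^2-1)}2\binom{q-1}m .$$

**Corollary 1.2.** For odd $q$, the number of arcs in $\mathbb F_q^2$ is
$$\bigl(1+O(e^{-c\sqrt q})\bigr)\,(5q^5-4q^4+3q^3-4q^2)\,2^{q-2}$$
for an absolute constant $c>0$.

The next bound also covers even $q$ and non-Desarguesian planes.

**Theorem 1.3.** In every projective plane of order $q$, and for every $m$, the number of $m$-arcs is at most
$$\exp\bigl(5\sqrt q(\log q)^{3/2}\bigr)\binom{q+2}{m}.$$

This implies (1), since $\binom{(1+\varepsilon)q}m\ge(1+\varepsilon/2)^m\binom{q+2}m$. It also bounds the total number of arcs by $2^{q+O(\sqrt q(\log q)^{3/2})}$.

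A standard sampling argument gives a complementary lower bound.

**Proposition 1.4.** There is $c>0$ such that $a(q,m)\ge q^{0.8m}\binom{2q}m$ for $\sqrt q\le m\le c\sqrt{q\log q}$.

Thus the exponent in Theorem 1.3, as a bound uniform in $m$, is optimal up to the constant $5$. Also, (1) fails up to $m=c\sqrt{q\log q}$. We do not lower the order of the threshold in (1), and a gap of a factor $\log q$ remains there.

Theorem 1.1 needs a structure theorem for sets that are only approximately arcs. Let $p$ be the characteristic of $\mathbb F_q$, and let $q_*$ be the least power of $p$ that is at least $\sqrt q$. For prime $q$ we have $q_*=q$.

**Theorem 1.5.** There is $c>0$ with the following property. Let $q$ be odd and $1\le t\le cq_*$. If $S\subseteq\mathrm{PG}(2,q)$ has at least $q-t$ points and at most $t^2$ collinear triples, then $S$ differs from a conic in $O(t)$ points.

For sets with no collinear triples this is due to Segre [Se] and Voloch [V1, V2]. See [BL] for an overview.

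### Method

Section 2 proves Theorem 1.3 by revealing a random arc point by point. The use of the lines through revealed points comes from [N], following [KLRS]. The use of conditioning to reduce correlations is in the spirit of Kozma and Samotij [KS].

Sections 3 and 4 attach a curve with many rational points to an approximate arc, and show that few such curves have degree close to $\sqrt q$. They build on Segre's envelope and on Voloch's use of the Stöhr–Voloch bound. Segre's lemma of tangents has been applied before to sets with long secants; see [BC]. We handle these secants with an error-locating polynomial, as in Berlekamp–Welch decoding.

Section 5 extracts approximate arcs from any large family of arcs, and Section 6 completes the proofs.

We write
$$n=q+2,\qquad L=\log q,\qquad \Lambda_0=5\sqrt q\,L^{3/2}.$$

## 2. The entropy of a random arc

Let $\mathcal A$ be a nonempty family of $m$-arcs in a projective plane of order $q$. Note that $m\le n$. Let $(x_1,\dots,x_m)$ be a uniformly random ordering of a uniformly random member of $\mathcal A$. This sequence is exchangeable. For $0\le i<m$ put
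$$h_i=H(x_{i+1}\mid x_1,\dots,x_i),\qquad e_i=h_i-\log(n-i).$$
By the chain rule,
$$\sum_{i=0}^{m-1}e_i=\log\Bigl(|\mathcal A|\Big/\binom nm\Bigr).\tag{2}$$
Define $\operatorname{exc}(\mathcal A)=\sum_i\max(e_i,0)$.

Fix $1\le i<m$ and condition on $F=(x_1,\dots,x_i)$. Let $\mu$ be the conditional law of $x_{i+1}$, and put $r=n-i$. Exactly $r$ lines through each $x_j$ contain no other point of $F$. The measure $\mu$ is supported on these lines, with $x_j$ removed.

Take independent samples $y,y'$ from $\mu$ and define
$$\sigma=\Pr(y=y'),\qquad c_j=\Pr(y\ne y'\text{ and }x_j,y,y'\text{ are collinear}).$$
The average $\gamma_i=\mathbb E\,c_j$ over $F$ does not depend on $j\le i$.

For each of the $r$ lines $\ell$ through $x_1$ just described, put $w_\ell=\mu(\ell)$ and $s_\ell=w_\ell-\max_{y\in\ell}\mu(y)$. Let $\psi(u)=u\log u-u+1\ge0$, and set
$$s=\sum_\ell s_\ell,\qquad D=\sum_\ell w_\ell\log(rw_\ell)=\frac1r\sum_\ell\psi(rw_\ell).$$
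By Cauchy–Schwarz,
$$\sigma+c_1=\sum_\ell w_\ell^2\ge\frac1r,\qquad c_1\ge\sum_\ell w_\ell s_\ell\ge\sum_\ell s_\ell^2\ge\frac{s^2}r.\tag{3}$$

**Lemma 2.1.** For $1\le i\le m-2$ we have $e_i-e_{i+1}\ge(i-1)\gamma_i$. In particular $e_1\ge e_2\ge\dots\ge e_{m-1}$.

*Proof.* Given $F$, both $x_{i+1}$ and $x_{i+2}$ have law $\mu$. Let $I_F$ be their mutual information, which is the relative entropy of their joint law with respect to $\mu\otimes\mu$. Then $h_i-h_{i+1}=\mathbb E I_F$.

The events defining $\sigma,c_1,\dots,c_i$ are disjoint, because no point in the support of $\mu$ lies on a line $x_jx_k$. The joint law gives all these events probability zero. Jensen's inequality and (3) give
$$I_F\ge-\log\Bigl(1-\sigma-\sum_{j=1}^ic_j\Bigr)\ge-\log\Bigl(1-\frac1r-\sum_{j=2}^ic_j\Bigr)\ge\log\frac r{r-1}+\sum_{j=2}^ic_j .$$
Now average over $F$. ∎

**Lemma 2.2.** For $2\le i<m$ we have $\mathbb Es\le\sqrt{q\gamma_i}$ and $e_i+\mathbb ED\le2L\,\mathbb Es+1/q$.

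*Proof.* The first bound follows from (3), since $r\le q$.

Given $F$, the line $x_1x_{i+1}$ has entropy $\log r-D$. Guessing that $x_{i+1}$ is the most likely point on this line fails with probability $s$. By Fano's inequality, the entropy of $x_{i+1}$ given the line is at most $s\log(e/s)+sL$. Finally, $s\log(e/s)\le sL+1/q$. ∎

**Proposition 2.3.** If $H(x_1)\le\log n+\lambda$ with $\lambda>0$, then
$$\operatorname{exc}(\mathcal A)\le\pi L\sqrt{2\lambda q}+3\lambda+2 .$$
In particular, $\operatorname{exc}(\mathcal A)\le\Lambda_0$ for every $\mathcal A$.

*Proof.* Put $f_i=e_i-1/q$. Since $h_1\le h_0$ and $e_2\le e_1$, we have $f_0,f_1,f_2\le\lambda$.

Suppose $i\ge2$ and $f_{i+1}>0$. The two lemmas give $f_i\ge f_{i+1}$ and $f_i-f_{i+1}\ge(i-1)f_i^2/(4qL^2)$. Hence
$$\frac1{f_{i+1}}-\frac1{f_i}\ge\frac{i-1}{4qL^2}.$$
So whenever $i\ge3$ and $f_i>0$, we have $1/f_i\ge1/\lambda+(i-2)^2/(8qL^2)$. Therefore
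$$\operatorname{exc}(\mathcal A)\le\frac mq+3\lambda+\int_0^\infty\frac{dx}{1/\lambda+x^2/(8qL^2)}\le2+3\lambda+\pi L\sqrt{2\lambda q}.$$
The plane has at most $qn$ points, so $\lambda=L$ is always admissible. The last assertion follows from $\pi\sqrt2<5$. ∎

Together with (2), this proves **Theorem 1.3**.

## 3. Rich curves

In Sections 3–5, $q$ is odd and the plane is $\mathrm{PG}(2,q)$. Fix a vector in $\mathbb F_q^3$ representing each point $P$. Let $P^*$ be the line $\ell_P(Z):=P\cdot Z=0$ in the dual plane. We allow points of the dual plane over $\overline{\mathbb F}_q$, and *rational* means defined over $\mathbb F_q$. We write $I_Z$ for intersection multiplicity at $Z$.

Let $\mathcal C$ be an absolutely irreducible curve over $\mathbb F_q$ in the dual plane, of degree $d\ge2$. Define
$$\omega_{\mathcal C}(P)=\frac2d\,\#\{Z:\ Z\text{ is a smooth rational point of }\mathcal C,\ I_Z(\mathcal C,P^*)=2\}.$$
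By Bézout's theorem, $0\le\omega_{\mathcal C}\le1$. Put $S_{\mathcal C}=\{P:\omega_{\mathcal C}(P)\ge1/2\}$. Call $\mathcal C$ *rich* if $\sum_P\omega_{\mathcal C}(P)\ge0.9q$. If $d=2$, then $S_{\mathcal C}$ is the conic dual to $\mathcal C$.

Let $g$ be the genus of the smooth model of $\mathcal C$, and $N$ its number of rational points. Then $g\le d^2/2$. A smooth point has only one tangent, so $N\ge\frac d2\sum_P\omega_{\mathcal C}(P)$. For a rich curve this gives $N\ge0.45dq$.

We use the following known results. Consider a base-point-free linear series over $\mathbb F_q$, of dimension $\rho$ and degree $E$, spanned by functions $M_0,\dots,M_\rho$. Let $D^{(k)}$ be the Hasse derivatives with respect to a separating variable. The *orders* $\epsilon_0<\dots<\epsilon_\rho\le E$ are the integers $k$ for which the row $(D^{(k)}M_i)_i$ is not in the span of the earlier rows.

- **(F1)** [SV, §1] If $j_0<\dots<j_\rho$ are the vanishing orders of the series at any point, then $\epsilon_i\le j_i$. If $\epsilon$ is an order and $p\nmid\binom\epsilon k$, then $k$ is an order.
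- **(F2)** [SV, Theorem 2.13] There are orders $0=\nu_0<\dots<\nu_{\rho-1}$ with $\rho N\le(2g-2)\sum\nu_i+(q+\rho)E$.
- **(F3)** (Weil) $N\le q+1+2g\sqrt q$.
- **(F4)** (Castelnuovo; for positive characteristic see [Ra] and [T, Lemma 1.6]) An irreducible nondegenerate curve of degree $E$ in $\mathbb P^\rho$, $\rho\ge2$, has geometric genus at most $E^2/(2(\rho-1))$.

The first lemma follows Voloch's argument [V1, V2]; see also [GPTU].

**Lemma 3.1.** Let $\mathcal C$ be rich of degree $d$.

1. $\sum_P\omega_{\mathcal C}(P)\le q+2+2d$.
2. If $3\le d<q/128$, the series cut out by conics has orders $0,1,2,3,4,Q$, where $Q$ is a power of $p$ and $q/(16d)\le Q\le2d$.
3. If $d\ge3$, then $d\ge q_*/128$.

*Proof.* At some smooth point, lines meet $\mathcal C$ with multiplicities $0,1,2$. By (F1), the series cut out by lines has orders $0,1,2$. Then (F2) gives $2N\le2d^2+(q+2)d$, which proves part 1.

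Let $d\ge3$. Conics cut out a series of dimension $5$ and degree $2d$. Products of two lines vanish to orders $0,\dots,4$ at the point above. So the orders are $0,1,2,3,4,\epsilon$ with $5\le\epsilon\le2d$. By (F2),
$$2.25\,dq\le(9+\epsilon)d^2+2(q+5)d .$$
Hence $q/4\le(9+\epsilon)d+10\le4\epsilon d$, that is, $\epsilon\ge q/(16d)$.

If $d<q/128$, then $\epsilon>8$. Let $Q$ be the largest power of $p$ not exceeding $\epsilon$. By Lucas' theorem and (F1), both $Q$ and $\epsilon-Q$ are orders. If $Q\neq\epsilon$, both are at most $4$, contradicting $\epsilon>8$. This proves part 2.

In that case $16d\ge\max(Q,q/Q)\ge q_*$. Otherwise $d\ge q/128\ge q_*/128$. This proves part 3. ∎

The next lemma is needed only for Theorem 1.1(b).

**Lemma 3.2.** For $1\le K\le q^{1/10}$, there are at most $q^{O(K^5)}$ rich curves of degree at most $K\sqrt q$.

*Proof.* Fewer than $q^5$ of them have degree $2$. Let $\mathcal C$ be rich with $3\le d\le K\sqrt q$, and take $Q$ from Lemma 3.1. We have $d\ge\sqrt q/128$, so (F3) gives $g\ge d\sqrt q/5$. In particular $g\ge d$ and $d^2/g\le5K$.

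Let $\mathbb K=\mathbb F_q(x,y)$ be the function field of $\mathcal C$, where $x,y$ are the affine coordinates. Let $M_0,\dots,M_5$ be the monomials of degree at most $2$ in two variables.

*Step 1: a relation over $\mathbb K^Q$* (as in [GV]). Let $z$ be a separating variable. Then $1,z,\dots,z^{Q-1}$ is a basis of $\mathbb K$ over $\mathbb K^Q$. The maps $D^{(k)}$ with $k<Q$ are $\mathbb K^Q$-linear, and the matrix $(D^{(k)}z^j)_{k,j<Q}$ is unitriangular. So the dimension of the $\mathbb K^Q$-span of the $M_i(x,y)$ equals the rank of $(D^{(k)}M_i(x,y))_{k<Q,\,i\le 5}$, which is $5$. Hence there are $\zeta_0,\dots,\zeta_5\in\mathbb K$, with some $\zeta_{i_0}=1$, such that
$$\sum_i\zeta_i^QM_i(x,y)=0.\tag{4}$$

Apply $D^{(0)},\dots,D^{(4)}$ to (4). This shows that $(\zeta_i^Q)_i$ is proportional to the nonzero vector of signed maximal minors of $(D^{(k)}M_i(x,y))_{k\le4,\,i\le5}$. These minors are Wronskians of five sections of $\mathcal O(2)$. They are therefore sections of $\mathcal O(10)\otimes\Omega^{\otimes10}$ on the smooth model, a line bundle of degree $10(d+2g-2)\le30g$. So the pole divisor of each $\zeta_i$ has degree at most
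$$30g/Q\le480\,gd/q.$$

*Step 2: each $\zeta=\zeta_i$ satisfies an equation of low degree.* Put
$$u=\lceil10^6K^2\rceil,\qquad v=\lceil10^6d^2/g\rceil=O(K).$$
For large $q$ we have $u<d$ and $v<Q$. The functions $x^ay^b\zeta^k$ with $a+b\le u$ and $k\le v$ have poles bounded by a common divisor of degree at most
$$ud+480\,vgd/q\le ud+960\cdot10^6\,d^3/q\le961ud.$$

Suppose these functions are linearly independent over $\mathbb F_q$. They are then independent over $\overline{\mathbb F}_q$, since $\mathcal C$ is absolutely irreducible. As they include $1,x,y$, they map $\mathcal C$ birationally onto a nondegenerate curve in $\mathbb P^\rho$, where $2(\rho-1)\ge vu^2$. Now (F4) gives $g\le961^2d^2/v<g$, a contradiction.

So there is a nonzero $G_i\in\mathbb F_q[X,Y,T]$ with $G_i(x,y,\zeta_i)=0$, of degree at most $u$ in $(X,Y)$ and at most $v$ in $T$. We take $G_{i_0}=T-1$. Let $a_i(X,Y)$ be the leading coefficient of $G_i$ in $T$. Since $u<d$, we have $a_i(x,y)\ne0$, and hence $\deg_TG_i\ge1$.

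There are at most $q^{O(u^2v)}=q^{O(K^5)}$ possibilities for the data $(Q,G_0,\dots,G_5)$.

*Step 3: the data leave $q^{O(1)}$ choices for $\mathcal C$.* Define
$$W(X,Y)=\prod_ia_i^{Qv^5}\cdot\prod_{(\alpha_0,\dots,\alpha_5)}\ \sum_i\alpha_i^QM_i(X,Y).$$
Here $\alpha_i$ runs, with multiplicity, over the roots of $G_i$ in an algebraic closure of $\mathbb F_q(X,Y)$.

The second product is symmetric in the roots of each $G_i$, and has degree at most $Qv^5$ in each root. So $W$ is a polynomial of degree $q^{O(1)}$, determined by the data. Since $a_i(x,y)\ne0$, the same formula computes $W(x,y)$ from the roots of the polynomials $G_i(x,y,T)$. By (4), $W(x,y)=0$.

It remains to show that $W\neq0$, for then $\mathcal C$ is one of its at most $\deg W$ components. Let $\mathbb S$ be the separable closure of $\mathbb F_q(X,Y)$. Each $\alpha_i$ has inseparable degree at most $v<Q$, so $\alpha_i^Q\in\mathbb S^p$. The monomials $X^aY^b$ with $a,b<p$ are linearly independent over $\mathbb S^p$, and they include all the $M_i$ because $p\ge3$. Since $\alpha_{i_0}=1$, no factor of $W$ vanishes. ∎

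## 4. A robust version of Segre's envelope

For $S\subseteq\mathrm{PG}(2,q)$, let $b(S)=\sum|\ell\cap S|^2$, where the sum is over the lines $\ell$ with $|\ell\cap S|\ge3$.

**Proposition 4.1.** There is $\delta>0$ with the following property. Let $t$ be an integer with $1\le t\le\delta q$. If $|S|\ge n-t$ and $b(S)\le t^2$, then there is a rich curve $\mathcal C$ of degree at most $18t$ with $|S\,\triangle\,S_{\mathcal C}|=O(t)$.

*Proof.* Counting along the lines through each point of $S$ gives $|S|(|S|-n)\le b(S)$. So $|S|\le n+t$. After deleting at most $2t$ points we may assume $|S|=n-t$.

Let $k_Z$ be the number of $P\in S$ with $Z\in P^*$. Points with $k_Z\ge2$ are rational, and $\sum_{k_Z\ge3}k_Z^2\le t^2$.

*Step 1: the lemma of tangents.* Write $Z^q$ for the coordinatewise $q$-th power. On $P^*$, both $Z$ and $Z^q$ are orthogonal to $P$. So $Z\times Z^q=\theta_P(Z)P$ for a form $\theta_P$ of degree $q+1$ on $P^*$. Its zeros are the $q+1$ rational points of $P^*$, and all are simple. For $P\in S$ define
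$$f_P=\theta_P\Big/\prod_{P'\in S\setminus\{P\}}\ell_{P'} .$$
This is a homogeneous rational function on $P^*$ of degree $n-|S|$. For $Z\in P^*$,
$$\operatorname{ord}_Zf_P=\begin{cases}2-k_Z&\text{if $Z$ is rational,}\\0&\text{otherwise.}\end{cases}\tag{5}$$

We claim that for distinct $P,P'\in S$ and $Z_0=P\times P'$,
$$f_P(Z_0)=-f_{P'}(Z_0)\ne0\qquad\text{whenever }k_{Z_0}=2.\tag{6}$$
Choose $V\in\mathbb F_q^3$ with $P\cdot V=0$ and $P'\cdot V=1$, and put $Z=Z_0+\xi V$. Then
$$Z\times Z^q=(\xi^q-\xi)\,Z_0\times V=(\xi-\xi^q)P,\qquad \ell_{P'}(Z)=\xi.$$
So $(\theta_P/\ell_{P'})(Z_0)=1$. If instead $P\cdot V=1$ and $P'\cdot V=0$, then $Z_0\times V=P'$, and so $(\theta_{P'}/\ell_P)(Z_0)=-1$. The remaining factors of $f_P$ and $f_{P'}$ coincide, and they are finite and nonzero at $Z_0$. This proves (6).

*Step 2: interpolation.* Choose a nonzero form $B_0$ over $\mathbb F_q$, of degree $4t$, with multiplicity at least $3k_Z$ at every point with $k_Z\ge3$. Such a form exists because there are more than $8t^2$ coefficients and at most $\sum_{k_Z\ge3}\binom{3k_Z+1}2\le5t^2$ linear conditions.

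By (5), $g_P=B_0f_P^2$ is a form of degree $6t$ on $P^*$, possibly zero. It vanishes to order at least $k_Z$ wherever $k_Z\ge3$.

Near any point $Z$, after dehomogenising, the $g_P$ with $Z\in P^*$ are restrictions of one regular function on the plane:

- For $k_Z=1$ this is clear.
- For $k_Z=2$ the two values at $Z$ agree, by (6).
- For $k_Z\ge3$, let $\Pi_P$ be the product of the $k_Z-1$ forms $\ell_{P'}$, $P'\in S\setminus\{P\}$, that vanish at $Z$. Then $g_P/\Pi_P$ is regular on $P^*$ at $Z$. Extend it to the plane near $Z$, multiply by $\Pi_P$, and sum over $P$.

Thus the $g_P$ define a section of $\mathcal O(6t)$ on the reduced curve $\bigcup_{P\in S}P^*$. Since $H^1(\mathbb P^2,\mathcal O(j))=0$ for all $j$, this section is the restriction of a form $A_0$ of degree $6t$ over $\mathbb F_q$.

Let $S_0$ be the set of the at most $4t$ points $P\in S$ with $\ell_P\mid B_0$. Write
$$A_0\prod_{P\in S_0}\ell_P^2\Big/B_0=A/B$$
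in lowest terms, so $\deg A\le14t$ and $\deg B\le4t$.

Now replace $S$ by $S\setminus S_0$, and redefine $k_Z$ and $f_P$ accordingly. This multiplies each remaining $f_P$ by $\prod_{P'\in S_0}\ell_{P'}$. We have $|S|\ge n-5t$, and (5) and (6) still hold. For every $P\in S$, neither $A$ nor $B$ vanishes identically on $P^*$, and
$$(A/B)|_{P^*}=f_P^2.\tag{7}$$

*Step 3: $A/B$ is not a square.* Suppose $A=A_1^2$ and $B=B_1^2$ over $\overline{\mathbb F}_q$. Then $A_1/B_1=\pm f_P$ on each $P^*$. The sign is constant on some $S_1\subseteq S$ with $|S_1|\ge q/3$.

Consider ordered pairs of distinct $P,P'\in S_1$, and put $Z_0=P\times P'$. At most $t^2$ pairs have $k_{Z_0}\ge3$. At most $4t|S_1|$ pairs have $k_{Z_0}=2$ and $B(Z_0)=0$. For small $\delta$ some pair remains. For that pair $f_P(Z_0)=f_{P'}(Z_0)$, which contradicts (6) because $q$ is odd.

Let $\Gamma$ be the product of the absolutely irreducible factors of $AB$ that have odd multiplicity. It defines a reduced curve over $\mathbb F_q$ of degree $d_0$, with $1\le d_0\le18t$. By (7), $I_Z(\Gamma,P^*)$ is even for all $P\in S$ and all $Z$. In particular,
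$$k_Z\le1\quad\text{at every smooth point $Z$ of }\Gamma.\tag{8}$$

*Step 4: special points contribute little.* Call $Z\in\Gamma$ *special* if it is singular on $\Gamma$, or lies on a component of $AB$ that is not a component of $\Gamma$. We claim that
$$\sum_{Z\text{ special}}\ \sum_{P\in S}I_Z(\Gamma,P^*)=O(d_0t).\tag{9}$$

Write $\Gamma=\Gamma_A\Gamma_B$ with $\Gamma_A\mid A$ and $\Gamma_B\mid B$. Fix $Z$, and factor $\Gamma_A$ into branches in the completed local ring $\widehat{\mathcal O}_Z$ of the plane. Each branch has a single tangent line. For each of the $k_Z$ lines $\ell=P^*$ through $Z$, let $G_\ell$ be the product of the branches tangent to $\ell$. Then
$$I_Z(\Gamma_A,\ell)\le\operatorname{mult}_Z\Gamma_A+I_Z(G_\ell,\ell),$$
and at most $\operatorname{mult}_Z\Gamma_A$ of the $G_\ell$ are nonunits.

By (5) and (7), $|I_Z(A,\ell)-I_Z(B,\ell)|\le2k_Z$. Since $G_\ell\mid A$, it follows that
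$$I_Z(G_\ell,\ell)\le2k_Z+\min\{I_Z(G_\ell,\ell),I_Z(B,\ell)\}\le2k_Z+I_Z(G_\ell,B).$$
The last inequality holds because the minimum is the length of $\widehat{\mathcal O}_Z/(G_\ell,B,\ell)$. Applying this to the nonunits $G_\ell$ and summing over $\ell$ gives
$$\sum_{P\in S}I_Z(\Gamma_A,P^*)\le3k_Z\operatorname{mult}_Z\Gamma_A+I_Z(\Gamma_A,B).$$
The same holds with $A$ and $B$ exchanged. As $A$ and $B$ are coprime, Bézout's theorem bounds the left side of (9) by
$$14d_0t+3\sum_{Z\text{ special}}k_Z\operatorname{mult}_Z\Gamma .$$

A reduced plane curve of degree $d_0$ satisfies $\sum_Z\operatorname{mult}_Z(\operatorname{mult}_Z-1)\le d_0^2$, by the genus bound for each component and Bézout's theorem for each pair of components. So the squared multiplicities of the singular points of $\Gamma$ sum to at most $2d_0^2$. We split the remaining sum into three parts.

- Singular points with $k_Z\le2$ contribute $O(d_0^2)$.
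- Singular points with $k_Z\ge3$ contribute at most $\sqrt2\,d_0t$, by Cauchy–Schwarz.
- There are at most $18d_0t$ smooth special points, by Bézout's theorem. Each contributes at most $1$, by (8).

This proves (9).

*Step 5: choosing the component.* Let $Z\in\Gamma\cap P^*$ be nonspecial, with $P\in S$. Exactly one component of $AB$ passes through $Z$, and it has an odd exponent $a$ in $A/B$. By (7),
$$a\,I_Z(\Gamma,P^*)=2\operatorname{ord}_Zf_P .$$
The left side is nonzero. By (5) and (8), $Z$ is therefore rational and the right side equals $2$. Since $I_Z(\Gamma,P^*)$ is even, it equals $2$.

The lines $P^*$, $P\in S$, have total intersection number $d_0|S|$ with $\Gamma$. By (9), there are at least $d_0(q-O(t))/2$ such nonspecial points. So some absolutely irreducible component $\mathcal C$ of $\Gamma$, of degree $d$, contains at least $d(q-O(t))/2$ of them. It is defined over $\mathbb F_q$, because it is the only component through a rational point of $\Gamma$. Also $d\ge2$, because it meets a line with multiplicity $2$.

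Thus $\sum_{P\in S}\omega_{\mathcal C}(P)\ge q-O(t)$, and $\mathcal C$ is rich if $\delta$ is small. Since $|S|\le n$, Lemma 3.1(1) gives
$$\sum_{P\in S}(1-\omega_{\mathcal C}(P))+\sum_{P\notin S}\omega_{\mathcal C}(P)=O(t).$$
Every point of $S\,\triangle\,S_{\mathcal C}$ contributes at least $1/2$ to the left side. We deleted only $O(t)$ points from the original set, so the proposition follows. ∎

**Proof of Theorem 1.5.** Since $k^2\le9\binom k3$ for $k\ge3$, we have $b(S)\le9t^2$. Apply Proposition 4.1 with $\lceil3t\rceil$ in place of $t$. For small $c$, the resulting curve has degree less than $q_*/128$. By Lemma 3.1(3) it has degree $2$, so $S_{\mathcal C}$ is a conic. ∎

## 5. Large families of arcs cluster around rich curves

**Proposition 5.1.** There are absolute constants $\delta_1,C_1>0$ with the following property. Let $\mathcal A$ be a nonempty family of $m$-arcs, and suppose that
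$$\frac{qL^2}m\le\Lambda\le\delta_1m,\qquad\operatorname{exc}(\mathcal A)\le\Lambda,\qquad|\mathcal A|\ge e^{-\Lambda}\binom nm .$$
Let $\mathcal R$ be the set of rich curves of degree at most $C_1\Lambda q/m$, and suppose $|\mathcal R|\le e^\Lambda$. Then for at least half of the arcs $X\in\mathcal A$ there is $\mathcal C\in\mathcal R$ with
$$|S_{\mathcal C}|\le n+C_1\Lambda q/m,\qquad|X\setminus S_{\mathcal C}|\le C_1\Lambda .$$

*Proof.* We use the notation of Section 2. Put $\tau=\Lambda/m$. Then $qL^2/m^2\le\tau\le\delta_1$. Since $m\le n$, we also have $\tau\ge1/q$, $\tau/m\ge1/q^2$ and $\Lambda\ge L^2/2$.

*Step 1: choosing how many points to reveal.* Let $m/4\le i\le m/2$. By monotonicity and (2),
$$ie_i\le\sum_{j=1}^ie_j\le\Lambda,\qquad(m-i)e_i\ge\sum_{j\ge i}e_j\ge-2\Lambda .$$
So $|e_i|\le4\tau$ throughout this range. By the pigeonhole principle we can fix $i\in[m/4,m/2-2]$ with $e_i-e_{i+2}=O(\tau/m)$. Then $q/2\le r\le q$, and Lemmas 2.1 and 2.2 give
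$$\gamma_i,\gamma_{i+1}=O(\tau/m^2),\qquad\mathbb Es=O(\sqrt{q\tau}/m)=O(\tau/L),\qquad\mathbb ED=O(\tau).\tag{10}$$

*Step 2: the set of likely points.* Given $F$, put
$$U=\{y:\mu(y)\ge1/(4r)\},\qquad S=F\cup U.$$
If one of the $r$ lines $\ell$ through $x_1$ misses $U$, then $rw_\ell\le1/2$ or $s_\ell\ge1/(4r)$. We have $\psi\ge1/7$ on $[0,1/2]$, so at most $r(7D+4s)$ of these lines miss $U$. Consequently
$$|S|\ge n-r(7D+4s),\qquad 1-\mu(U)\le s+\tfrac14(7D+4s).\tag{11}$$
Also $u\le\psi(u)+2$ for all $u\ge0$. Applying this to $u=rw_\ell$ for the lines joining $x_1$ to the points of a set $T$, we get
$$\mu(T)\le D+2|T|/r\qquad\text{for every set }T.\tag{12}$$

*Step 3: $S$ is an approximate arc.* Let $\mu_y$ be the law of $x_{i+2}$ given $F$ and $x_{i+1}=y$. For distinct $y,y'\in U$, say that $y$ *repels* $y'$ if $\mu_y(y')<\mu(y')/2$. Let $R_2$ be the number of ordered repelling pairs. Let $R_3$ be the number of ordered collinear triples $(y,y',y'')$ of distinct points of $U$ in which $y$ repels neither $y'$ nor $y''$.

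We claim that $b(S)\le5(R_2+R_3)$. Consider a line containing $k\ge3$ points of $S$. It contains at most one point of $F$.

- If it contains one, all $(k-1)(k-2)\ge k^2/5$ ordered pairs of its other points are repelling.
- If it contains none, take one of its $k$ points $y$, and let $a$ be the number of the other $k-1$ points that $y$ does not repel. Then $y$ contributes $(k-1-a)+a(a-1)\ge k-2$ to $R_2+R_3$. So the line contributes at least $k(k-2)\ge k^2/3$.

This proves the claim.

To bound $R_2$, write the mutual information from Lemma 2.1 as
$$I_F=\sum_{y,y'}\mu(y)\mu(y')\,\psi\Bigl(\frac{\mu_y(y')}{\mu(y')}\Bigr)\ge\sigma+\frac{R_2}{112r^2}.$$
The sum is over the support of $\mu$, and the term $\sigma$ comes from the diagonal. By (3), $\sigma\ge1/r-c_1$. Hence
$$\frac{\mathbb ER_2}{112r^2}\le e_i-e_{i+1}+\log\frac r{r-1}-\frac1r+\gamma_i=O(\tau/m).$$

To bound $R_3$, compute $\gamma_{i+1}$ using the lines through $x_{i+1}$. Each triple counted by $R_3$ contributes $\mu(y)\mu_y(y')\mu_y(y'')\ge1/(256r^3)$. So $\mathbb ER_3\le256r^3\gamma_{i+1}$. Altogether,
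$$\mathbb E\,b(S)=O(q^3\tau/m^2)=O(\tau^2q^2).\tag{13}$$

*Step 4: applying the envelope.* By (10), (13) and Markov's inequality, with probability at least $0.9$ we have $D,s=O(\tau)$ and $b(S)=O(\tau^2q^2)$. Fix such an $F$.

By (11), if $\delta_1$ is small, Proposition 4.1 applies with some $t=O(\tau q)$. For large $C_1$ it gives a curve $\mathcal C=\mathcal C(F)\in\mathcal R$ with $|S\,\triangle\,S_{\mathcal C}|=O(\tau q)$. As noted in its proof, $|S|\le n+t$, so $|S_{\mathcal C}|\le n+O(\tau q)$.

By (11), and by (12) with $T=S\setminus S_{\mathcal C}$, we have $1-\mu(S_{\mathcal C})=O(\tau)$. Given $F$, each of $x_{i+1},\dots,x_m$ has law $\mu$. So with conditional probability at least $0.9$, the set $Y=\{x_{i+1},\dots,x_m\}$ has $O(\tau m)=O(\Lambda)$ points outside $S_{\mathcal C}$.

It remains to control the revealed points. Given $X=\{x_1,\dots,x_m\}$, the set $Y$ is a uniformly random subset of $X$ of size $m-i\ge m/2$. Suppose $\mathcal C'\in\mathcal R$ has $k:=|X\setminus S_{\mathcal C'}|\ge32\Lambda$. The Chernoff bound for the hypergeometric distribution gives
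$$\Pr\bigl(|Y\setminus S_{\mathcal C'}|<k/4\bigr)\le e^{-k/16}\le e^{-2\Lambda}.$$
Since $|\mathcal R|\le e^\Lambda$, with probability at least $0.9$ this event occurs for no such $\mathcal C'$.

So with probability at least $0.7$ the curve $\mathcal C(F)$ exists and $|X\setminus S_{\mathcal C(F)}|=O(\Lambda)$. As $X$ is uniform on $\mathcal A$, the proposition follows. ∎

## 6. Completing the proofs

We first count arcs that are close to a conic but not contained in it.

**Lemma 6.1.** There are absolute constants $\beta,c,C>0$ with the following property. Let $q$ be odd and $C\sqrt qL^{3/2}\le m\le q+1$. Then at most $e^{-cm^2/q}\binom nm$ of the $m$-arcs $X$ satisfy $1\le|X\setminus\mathcal K|\le\beta m$ for some conic $\mathcal K$.

*Proof.* Assume $\beta\le1/2$. Fix $\mathcal K$ and the arc $W=X\setminus\mathcal K$, of size $k$. Put $j=\min(k,\lceil q/m\rceil)$.

The secants of $\mathcal K$ through a point of $W$ form a matching on $\mathcal K$ with at least $(q-1)/2$ edges. Since $W$ is an arc, each edge belongs to at most two of these matchings. So the union $G$ of $j$ of them has at least $j(q-1)/4$ edges and maximum degree at most $j$. The set $X\cap\mathcal K$ is independent in $G$.

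Select each point of $\mathcal K$ independently with probability $\rho=m/(4(q+1))$, and note that $j\rho\le1/2$. By Janson's inequality [JLR, Theorem 2.18], the selected set is independent with probability at most
$$\exp\Bigl(-\frac{e(G)\rho^2}{1+2j\rho}\Bigr)\le\exp\Bigl(-\frac{jm^2}{130q}\Bigr).$$
By Markov's inequality, the selected set has size at most $m-k$ with probability at least $1/2$. The proportion of independent sets among the sets of a given size is nonincreasing in that size. So $G$ has at most $2e^{-jm^2/(130q)}\binom n{m-k}$ independent sets of size $m-k$.

*Case $k\le q/m$.* Here $j=k$. There are at most $q^{3k}$ choices for $W$, and $\binom n{m-k}\le n^k\binom nm$. So the number of arcs is at most
$$2q^{5k}e^{-km^2/(130q)}\binom nm\le e^{-m^2/(400q)}\binom nm .$$

*Case $k>q/m$.* Here $j\ge q/m$. By Theorem 1.3 there are at most $e^{\Lambda_0}\binom nk$ choices for $W$. Moreover,
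$$\frac{\binom nk\binom n{m-k}}{\binom nm}=\binom mk\frac{\binom nk}{\binom{n-m+k}k}\le\binom{2m}k^2\le(2e/\beta)^{2\beta m}.$$
For the first inequality, the fraction $\binom nk/\binom{n-m+k}k$ is at most $\binom{2m}k$ if $m\ge n/2$, and at most $2^k\le\binom{2m}k$ otherwise. Choose $\beta$ so that the last expression is at most $e^{m/400}$, and $C$ so that $\Lambda_0\le m/400$. The number of arcs is then at most $2e^{-m/400}\binom nm$.

Summing over $k$ and $\mathcal K$ costs a factor of at most $q^6$. This is absorbed because $m^2/q\ge C^2L^3$. ∎

**Proof of Theorem 1.1.** Let $\mathcal A$ be the family of $m$-arcs that have more than $\beta m$ points outside every conic. Put $\Lambda=\kappa m$ in case (a) and $\Lambda=\kappa m/\sqrt q$ in case (b), where $\kappa>0$ is a small absolute constant. In both cases $qL^2/m\le\Lambda\le\delta_1m$.

By Lemma 6.1 and the inequality $\binom nm\le n\binom{q+1}m$, the first assertion of the theorem will follow from
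$$|\mathcal A|<e^{-\Lambda/2}\binom nm.\tag{14}$$

*Claim.* No subfamily $\mathcal A'\subseteq\mathcal A$ satisfies both $|\mathcal A'|\ge e^{-\Lambda}\binom nm$ and $\operatorname{exc}(\mathcal A')\le\Lambda$.

Indeed, for small $\kappa$ we have $C_1\Lambda q/m<q_*/128$ and $C_1\Lambda\le\beta m$. By Lemma 3.1(3), the set $\mathcal R$ in Proposition 5.1 then contains only curves of degree $2$. So $|\mathcal R|\le q^5\le e^\Lambda$. The proposition gives a member of $\mathcal A'$ with at most $\beta m$ points outside a conic. This contradicts the definition of $\mathcal A$ and proves the claim.

Now suppose that (14) fails.

In case (a), Proposition 2.3 gives $\operatorname{exc}(\mathcal A)\le\Lambda_0\le\Lambda$ once $C\ge5/\kappa$. This contradicts the claim.

In case (b) we have
$$\kappa q^{5/12}L^{3/2}\le\Lambda\le\Lambda_0,\qquad\Lambda_0/m\le5q^{-5/12}.$$
We apply Proposition 5.1 to $\mathcal A$ with $\Lambda_0$ in place of $\Lambda$. The relevant curves have degree at most $5C_1q^{1/12}\sqrt q$. By Lemma 3.2,
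$$\log|\mathcal R|=O(q^{5/12}L)=o(\Lambda),$$
so all the hypotheses hold. By the pigeonhole principle there are a single set $T=S_{\mathcal C}$ and a subfamily $\mathcal A'\subseteq\mathcal A$ such that
$$|\mathcal A'|\ge\frac{|\mathcal A|}{2|\mathcal R|}\ge e^{-\Lambda}\binom nm,\qquad|T|\le\bigl(1+O(q^{-5/12})\bigr)n,$$
and every $X\in\mathcal A'$ has $|X\setminus T|=O(q^{-5/12}m)$.

Let $x_1$ be a random point of a random member of $\mathcal A'$. Splitting according to whether $x_1\in T$ gives
$$H(x_1)\le\log n+O(q^{-5/12}L).$$
Proposition 2.3 now yields $\operatorname{exc}(\mathcal A')=O(q^{7/24}L^{3/2})\le\Lambda$. This contradicts the claim, so (14) holds.

It remains to count the $m$-subsets of conics that lie in $\mathbb F_q^2$. Every conic has $q(q-1)/2$ external lines, $q+1$ tangents and $q(q+1)/2$ secants. The projective group is transitive on lines. So the numbers of conics with $q+1$, $q$ and $q-1$ affine points are, respectively,
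$$\frac{q^3(q-1)^2}2,\qquad q^2(q^2-1),\qquad\frac{q^3(q^2-1)}2 .$$
Two conics share at most four points. Hence exactly $M(q,m)$ of the $m$-arcs in $\mathbb F_q^2$ lie on a conic. Since $M(q,m)\ge\binom{q+1}m$, the formula for $a(q,m)$ follows. ∎

**Proof of Corollary 1.2.** For odd $q$, an arc has at most $q+1$ points (Bose; see [BL]). By Theorem 1.3, the sizes $m<q/4$ contribute at most $2^{0.9q}$ to $\sum_ma(q,m)$. They also contribute at most $2^{0.9q}$ to $\sum_mM(q,m)$. For $m\ge q/4$ apply Theorem 1.1(b). Finally,
$$\sum_mM(q,m)=2^q\Bigl(q^3(q-1)^2+q^2(q^2-1)+\tfrac14q^3(q^2-1)\Bigr)=(5q^5-4q^4+3q^3-4q^2)\,2^{q-2}.\qquad∎$$

**Proof of Proposition 1.4.** Here $q$ may be even or odd. Select each point of $\mathbb F_q^2$ independently with probability $q^{-1.4}$. With probability at least $1/2$, the selected set has at least $q^{0.6}/2$ points, at most $10q^{0.8}$ collinear triples, and at most $10q^{0.4}$ collinear quadruples.

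Delete one point from each collinear quadruple, and every point that lies in more than $\Delta=200q^{0.2}$ collinear triples. At least $q^{0.6}/4$ points remain. Their collinear triples form a linear $3$-uniform hypergraph of maximum degree at most $\Delta$.

By Duke, Lefmann and Rödl [DLR], such a hypergraph on $v$ vertices has an independent set of size $\Omega(v\sqrt{\log\Delta/\Delta})$. So with probability at least $1/2$, the selected set contains an arc of size at least $c\sqrt{qL}$. The union bound gives $a(q,m)\,q^{-1.4m}\ge1/2$ for all $m\le c\sqrt{qL}$. For $m\ge\sqrt q$ we have $\binom{2q}m\le(2e\sqrt q)^m$, and the result follows. ∎
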